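# Sampling a polytope in Õ(√n) iterations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We sample from the uniform distribution, or any exponential distribution, on a polytope with $m$ constraints in $\mathbb R^n$ in $\tilde O(\sqrt n)$ iterations of amortized cost $\tilde O(mn)$. No warm start or rounding is needed. The iteration count matches that of the Lee–Sidford interior-point method for linear programming. For $m=O(n)$, the running time of polytope sampling drops from $\tilde O(n^{\omega+1})\approx n^{3.37}$ to $\tilde O(n^{2.5})$. We also estimate the volume to relative error $\varepsilon$ in time $\tilde O(mn^2/\varepsilon^2)$.

## 1. Introduction

Laddha, Lee and Vempala [1] proposed an interior-point theory for sampling. They asked whether a polytope can be sampled in $O(n)$ steps, each costing at most a matrix multiplication. Mangoubi and Vishnoi [2] asked whether sampling can match the running time of linear programming methods.

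The best previous bounds are below. Logarithmic factors are omitted, and $\omega<2.372$ is the matrix multiplication exponent.

| Source | Iterations | Cost per iteration |
|---|---|---|
| Lee–Vempala [3] | $mn^{2/3}$ | $mn^{\omega-1}$ |
| Gatmiry–Kelner–Vempala [4] | $m^{1/3}n^{4/3}$ | an exact ODE solve |
| Kook [5] | $n^{41/16}$ | $mn^{\omega-1}$ |
| Chen–Kook [6], Y. Lu [7] (warm start) | $n^2$ | $mn^{\omega-1}$ |
| Liu–Peng–Stepin–Tang [8] (includes rounding) | $n^3$ | a membership query |
| Gu–Shi–Tian–Yang [9] | $m$ | $mn^{\omega-1}$ |
| **This paper** | $\sqrt n$ | $mn$, amortized |

The $n^2$ bound was stated in [1], but that proof has a gap; see [5, 6]. For volume, the previous bounds are $\tilde O(m^2n^{\omega-1/3}/\varepsilon^2)$ operations [3] and $\tilde O(n^3/\varepsilon^2)$ membership queries [8]. The latter gives $mn^3/\varepsilon^2$ even if each query is charged only $m$ operations.

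### Results

The input consists of $K=\{x\in\mathbb R^n:Ax\ge b\}$ with $m$ constraints, balls $B(x_0,r)\subseteq K\subseteq B(x_0,R)$, a vector $\theta_*$, and $\varepsilon\in(0,1/2)$. Put
$$L=C_*\log\big(m(R/r)(2+R|\theta_*|)/\varepsilon\big),$$
where $C_*$ is a large absolute constant. The notation $\tilde O$ hides fixed powers of $L$. We count real operations: arithmetic, comparisons, $\sqrt{\cdot}$, $\exp$, $\log$, and scalar uniform or Gaussian draws.

**Theorem 1.** There is an algorithm whose output is within total variation distance $\varepsilon$ of the density proportional to $e^{-\theta_*\cdot x}\mathbf 1_K(x)$. It takes $\tilde O(\sqrt n)$ path-following steps and $\tilde O(mn^{3/2})$ expected operations in total.

**Theorem 2.** There is an algorithm that, with probability at least $3/4$, estimates $\operatorname{vol}K$ within a factor $1\pm\varepsilon$. It uses $\tilde O(mn^2/\varepsilon^2)$ expected operations.

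Theorem 1 improves on the step count asked for in [1] by a factor $\sqrt n$. The sampler is an adaptive, non-reversible process, and we make no claim about the Dikin walk itself. Taking $\theta_*$ large solves linear programs, and on dense inputs our time equals that of Lee and Sidford [10, 11]. Later LP algorithms, such as [12], are faster in various regimes. We do not analyze bit complexity or optimize logarithmic factors.

### Method and credit

We anneal through densities proportional to $e^{-\theta\cdot x}\prod_i s_i(x)^{tw_i}$, where $s_i$ is the $i$-th slack. There are two main ingredients.

1. **A fast sampler for one such density (Section 3).** A particle that bounces off each barrier term separately mixes in time $\tilde O(t^{-1/2})$. A unit of time costs $\tilde O(mn)$ to simulate. This requires $w$ to be approximately the Lewis weights associated with the *mean* slacks.
2. **A way to maintain the weights (Section 4).** The mean slacks themselves depend on $w$. We write this fixed-point condition as a strongly monotone system, and track its solution using polylogarithmically many samples at a time.

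The path has $\tilde O(\sqrt n)$ steps. Fresh samples are needed only once every $t^{-1/2}$ steps, which exactly offsets their cost.

The dynamics is a factorized bouncy particle sampler [13] with a constant force. Pairing the velocity with a Brenier displacement to prove entropy decay is due to J. Lu [14], and was developed for Hamiltonian and bouncy dynamics in [15, 16, 17]. Square-root acceleration for reflected dynamics appears in [18] and is used in [8]. The weights, the mixed norm and the soft-max potential adapt ideas of [10]. The matrix maintenance adapts [11, 12]. Checking distant constraints rarely comes from [19]. Annealing in $\sqrt n$ phases comes from [20], with barrier versions in [3, 9].

### Conventions

The constants $c,C$, and those in $\lesssim$ and $\asymp$, are absolute and independent of $C_*$. For matrices these symbols refer to the Loewner order. A quantity is *negligible* if it is at most $Ce^{-cL}$. We choose $C_*$ last, so negligible quantities remain negligible after multiplication by fixed powers of $m$, $L$, $R/r$ and $1/\varepsilon$. We write $\|y\|_u^2=\sum_iu_i|y_i|^2$ and $|a|_M^2=a^\top Ma$. The subexponential norm is $\|\cdot\|_{\psi_1}$.

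## 2. Barrier measures

Let $\Omega=\{x\in\mathbb R^d:s_i(x)=a_i\cdot x-b_i>0,\ i\le m\}$ be bounded and nonempty, with all $a_i\ne0$. For $u\in(0,\infty)^m$ define
$$\pi=\pi_{u,\theta}\propto e^{-U}\mathbf 1_\Omega,\qquad U(x)=\theta\cdot x-\sum_i u_i\log s_i(x).$$
Put $\bar x=\mathbb E_\pi x$, $\bar s_i=s_i(\bar x)$ and $\ell_i=\mathbb E_\pi\log s_i$. We use three standard facts about log-concave measures.

* A nonnegative log-concave variable $Y$ of mean one, such as $s_i/\bar s_i$, satisfies
$$\Pr(Y\le y)\le Cy,\qquad \Pr(Y\ge y)\le Ce^{-cy}.\tag{1}$$
Hence $e^{\ell_i}\asymp\bar s_i$ and $\|\log s_i-\ell_i\|_{\psi_1}\lesssim1$.
* The Brascamp–Lieb inequality states that $\operatorname{Var}f\le\mathbb E|\nabla f|^2_{(\nabla^2U)^{-1}}$. As with any Poincaré inequality, a pointwise bound $a$ on this gradient norm gives $\|f-\mathbb Ef\|_{\psi_1}\lesssim a$ [21, §§4.4, 4.9].
* $\operatorname{Var}U\le d$ [22].

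Along a path of parameters $(u,\theta)$, the *score* is $f=\sum_i\dot u_i\log s_i-\dot\theta\cdot x$. The derivative of $\mathbb Eg$ along the path is $\operatorname{Cov}(g,f)$. The *length* of the path is the integral of $\|f-\mathbb Ef\|_{\psi_1}$.

**Lemma 3.**

(a) For $f=\sum_i u_ip_i\log s_i$, we have $\operatorname{Var}f\le\|p\|_u^2$ and $\|f-\mathbb Ef\|_{\psi_1}\lesssim\|p\|_u$.

(b) If $\sum_iu_i\lesssim d$, then $\|\theta\cdot(x-\bar x)\|_{\psi_1}\lesssim\sqrt d$.

(c) If $f$ has standard deviation $a$, the vector $(\operatorname{Cov}(\log s_i,f))_i$ has sup norm $O(a)$ and $u$-norm at most $a$.

(d) If $\pi,\pi'$ are joined by a path of length $a\le c/L$, then $\|\ell-\ell'\|_\infty\lesssim a$, and $\pi(S)\le2\pi'(S)+e^{-L}$ for every measurable $S$.

*Proof.* (a) We have $\nabla^2U=\sum_i u_ia_ia_i^\top/s_i^2$. By Cauchy–Schwarz, $|\nabla f\cdot v|\le\|p\|_u|v|_{\nabla^2U}$ for all $v$. Apply Brascamp–Lieb.

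(b) By (a), $\operatorname{Var}(\theta\cdot x)\le2d+2\sum_i u_i$. For a centered log-concave variable, the $\psi_1$ norm is comparable to the standard deviation.

(c) The first bound follows from (1). The second follows from (a) by duality.

(d) The first claim follows from (c). For the second, truncating the centered score gives
$$|\operatorname{Cov}(\mathbf 1_S,f)|\lesssim L\,\|f-\mathbb Ef\|_{\psi_1}\big(\pi(S)+e^{-L}\big).$$
So $\pi(S)+e^{-L}$ changes by a factor at most $e^{CLa}\le2$ along the path. ∎

The next lemma will bound the number of bounces. It holds however small the $u_i$ are.

**Lemma 4.** Suppose $\sum_iu_i\lesssim d$, and let $Q=\sum_iu_i\bar s_i/s_i$. Then $\mathbb EQ\lesssim d$, and $\mathbb E[Q\,\mathbf 1\{s_j\le C\bar s_j/d\}]\lesssim1$ for each $j$.

*Proof.* Let $Y=s_j/\bar s_j$ and let $\chi$ be Lipschitz. Integrate by parts with the vector field $\chi(Y)(x-\bar x)$. The density vanishes on $\partial\Omega$ and has an integrable gradient, so
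$$\mathbb E[\chi(Y)Q]=\mathbb E\Big[\chi(Y)\Big(d+\sum_i u_i-\theta\cdot(x-\bar x)\Big)\Big]+\mathbb E[\chi'(Y)(Y-1)].$$
Taking $\chi=1$ proves the first claim.

For the second, let $\chi$ equal $1$ on $[0,C/d]$, vanish beyond $2C/d$, and be linear in between. By (1), $\Pr(Y\le2C/d)\lesssim1/d$. Each term on the right is therefore $O(1)$. For the term containing $\theta$, use Cauchy–Schwarz and Lemma 3(b). ∎

## 3. The bouncing particle

Let $e^{-L}\le t\le1$. Call a matrix $M\succ0$ *adapted to $\pi$ at level $t$* if
$$|a_i|_M\lesssim\bar s_i\quad\text{for all }i,\tag{A1}$$
$$\sum_i u_i\,a_ia_i^\top/\bar s_i^2\gtrsim tM^{-1},\tag{A2}$$
$$\sum_i u_i\,a_ia_i^\top/|a_i|_M^2\lesssim M^{-1}.\tag{A3}$$
We assume this throughout the section. Condition (A3) implies $u_i\lesssim1$ and $\sum_iu_i\lesssim d$.

A *flight* from $x$ draws $v\sim N(0,M)$ and follows $\dot x=v$, $\dot v=-M\theta$. For each $i$, the particle *bounces* at rate $\lambda_i$, where
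$$\lambda_i(x,v)=u_i\frac{(a_i\cdot v)_-}{s_i(x)},\qquad v\mapsto v-2\frac{a_i\cdot v}{|a_i|_M^2}Ma_i .$$
The flight ends at an independent exponential time of mean $t^{-1/2}$. The procedure **Mix** performs $\lceil CL^3\rceil$ successive flights.

In the proofs of Lemma 5 and Proposition 6 we change coordinates so that $M=I$, and write $\hat a_i=a_i/|a_i|$.

### 3.1 Invariance

**Lemma 5.** Started from $\mu=\pi\otimes N(0,M)$, the motion is well defined and stationary. It has $O(d)$ expected bounces per unit time.

*Proof.* The integral of $\lambda_i$ is $u_i$ times the total decrease of $\log s_i$. So almost surely no arc reaches $\partial\Omega$ without a bounce.

Fix finitely many bounce times and labels in $[0,\tau]$. The corresponding path from $(x,v)$ to $(x',v')$ has density
$$\mu(x,v)\prod_{\text{bounces}}\lambda_i\cdot\exp\Big(-\int_0^\tau\sum_i\lambda_i\Big).$$
The map $(x,v)\mapsto(x',-v')$ preserves Lebesgue measure, and the reversed path has the same rate at each bounce. The energy $|v|^2/2+\theta\cdot x$ is conserved, and
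$$\sum_i\big(\lambda_i(x,v)-\lambda_i(x,-v)\big)=-\frac{d}{d\tau}\sum_iu_i\log s_i.$$
Thus a path and its reversal have the same density. It follows that the law at time $\tau$, restricted to paths with finitely many bounces, is at most $\mu$.

The expected number of bounces before time $\tau$ or explosion is therefore at most $\tau\,\mathbb E_\mu\sum_i\lambda_i$. By (A1) and Lemma 4 this is $O(\tau d)$. So there is no explosion, and the law at time $\tau$ equals $\mu$. ∎

### 3.2 Mixing

The weights will depend on earlier samples. We therefore need the particle to forget whatever has been recorded about it.

**Proposition 6.** Let $X_0\sim\pi$, and let $Z$ be a jointly distributed finite-valued variable of entropy at most $e^L$. Apply Mix to $X_0$ with fresh randomness, obtaining $X'$. Then the law of $(Z,X')$ is within negligible total variation distance of $\operatorname{law}(Z)\otimes\pi$.

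*Proof.* We first study one flight started from a law $\rho_0$ with $\rho_0/\pi$ bounded. Let $(X,V)$ be its final state and $\rho_1$ the law of $X$. Put
$$D_j=\mathrm{KL}(\rho_j\|\pi),\qquad W_j=W_2(\rho_j,\pi),\qquad D_v(X)=\mathrm{KL}\big(\operatorname{law}(V\mid X)\,\|\,N(0,I)\big).$$
Lemma 5, data processing and the chain rule give
$$\mathbb ED_v(X)\le D_0-D_1.\tag{2}$$

*Step 1: differentiate a transport potential twice.* Let $T=\nabla\Phi$ be the Brenier map from $\rho_1$ to $\pi$. Take $\Phi$ convex on $\mathbb R^d$ with gradients in $\overline\Omega$, and put $\varphi=|x|^2/2-\Phi$. (See [23] for the transport facts used here.) Kantorovich duality gives
$$\int\varphi\,d(\rho_1-\rho_0)\ge\tfrac12(W_1^2-W_0^2).$$

Suppose for now that $\Phi$ is smooth. Let $\mathcal L$ be the generator of the motion. Since the flight time is exponential, Dynkin's formula gives
$$\mathbb E\,\mathcal Lg(\text{end})=\sqrt t\,\big(\mathbb Eg(\text{end})-\mathbb Eg(\text{start})\big).$$
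Apply this to $g=\varphi$, and then to $g=\mathcal L\varphi=v\cdot(x-T(x))$, whose initial mean is zero. The result is $t\int\varphi\,d(\rho_1-\rho_0)=\mathbb E\mathcal L^2\varphi(X,V)$.

Write $T=T(X)$ and $z_i=\log(s_i(T)/s_i(X))$. Computing $\mathcal L^2\varphi$ gives
$$\frac t2(W_1^2-W_0^2)\le\mathbb E\Big[V^\top(I-\nabla^2\Phi)V-\theta\cdot(X-T)-\sum_i2u_i(\hat a_i\cdot V)_-^2(e^{z_i}-1)\Big].\tag{3}$$

For general $\Phi$, apply the identity to its mollifications and pass to the limit. Their gradients converge boundedly almost everywhere. The law of $(X,V)$ is at most a multiple of $\mu$, under which $|v|^2/s_i$ is integrable, so all first-order terms converge. The mollified Hessians are positive semidefinite and converge almost everywhere to the Alexandrov Hessian. Fatou's lemma then gives (3) with that Hessian.

*Step 2: extract the entropy.* The Monge–Ampère equation $\rho_1(X)=\pi(T)\det\nabla^2\Phi(X)$ holds almost surely. Equivalently,
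$$-\log\det\nabla^2\Phi=-\log\frac{\rho_1}{\pi}(X)+\theta\cdot(X-T)+\sum_iu_iz_i .$$
The Gibbs variational inequality, applied to $v\mapsto\frac12v^\top(I-\nabla^2\Phi)v$, gives
$$\mathbb E[V^\top(I-\nabla^2\Phi)V\mid X]\le2D_v(X)-\log\det\nabla^2\Phi .$$
Substitute both into (3). The terms containing $\theta$ cancel. With $\alpha_i=2\,\mathbb E[(\hat a_i\cdot V)_-^2\mid X]$, we obtain
$$\frac t2(W_1^2-W_0^2)+D_1\le2\,\mathbb ED_v+\sum_iu_i\,\mathbb E\big[z_i-\alpha_i(e^{z_i}-1)\big].\tag{4}$$

*Step 3: control the bounce terms.* Given $X$, Talagrand's inequality couples $V$ with a standard Gaussian $G$ so that $\mathbb E[|V-G|^2\mid X]\le2D_v(X)$. Since $2\,\mathbb E(\hat a_i\cdot G)_-^2=1$, the triangle inequality in $L^2$ and (A3) give
$$\sum_iu_i(\sqrt{\alpha_i}-1)^2\le2\sum_iu_i\,\mathbb E[(\hat a_i\cdot(V-G))^2\mid X]\lesssim D_v(X).\tag{5}$$
We claim that for all $\alpha\ge0$ and $z\in\mathbb R$,
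$$z-\alpha(e^z-1)\le-\tfrac15\min(z^2,1)+CL(\sqrt\alpha-1)^2+(z-L)_+ .\tag{6}$$

Suppose $|\alpha-1|\le0.1$. Since $e^z-1-z\ge\frac13\min(z^2,|z|)$, the left side is at most $-0.3\min(z^2,|z|)+|1-\alpha||z|$. This is at most $-0.2\min(z^2,1)+2.5(1-\alpha)^2$.

Suppose instead $|\alpha-1|>0.1$. Then $(\sqrt\alpha-1)^2\gtrsim1+\alpha$, while the left side is at most $L+\alpha+(z-L)_+$. This proves (6).

Now put $Y_i=\max(s_i(X),s_i(T))/\bar s_i$. By (A2),
$$t|X-T|^2\lesssim\sum_iu_iY_i^2\min(z_i^2,1)\le L^2\sum_iu_i\min(z_i^2,1)+\sum_iu_iY_i^2\mathbf 1\{Y_i>L\}.$$
Combining this with (2) and (4)–(6) yields
$$\frac t2(W_1^2-W_0^2)+\frac{ct}{L^2}W_1^2+D_1\le CL(D_0-D_1)+\mathrm{err},$$
where $\mathrm{err}=\sum_iu_i\,\mathbb E[(z_i-L)_++Y_i^2\mathbf 1\{Y_i>L\}]$. So $\Psi_j=CLD_j+\frac t2W_j^2$ satisfies
$$(1+c/L^2)\,\Psi_1\le\Psi_0+\mathrm{err}.\tag{7}$$

*Step 4: average over $Z$.* Apply (7) to each flight, conditionally on $Z$. The conditional laws have bounded density relative to $\pi$. After averaging over $Z$, both $X$ and $T$ have law $\pi$. By (1), the averaged error term is negligible.

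Initially, the average of $D_0$ is $I(Z;X_0)\le e^L$. The independent coupling, (A2) and (1) bound the average of $tW_0^2$ by $C\sum_iu_i\operatorname{Var}(s_i)/\bar s_i^2\lesssim d$. After $CL^3$ flights the average of $\Psi$ is therefore negligible, and so is $I(Z;X')$. Pinsker's inequality finishes the proof. ∎

### 3.3 Simulation

**Proposition 7.** Suppose we are given $M$, all vectors $Ma_i$, numbers $\hat s_i\asymp\bar s_i$, and an $O(md)$-time sampler for $N(0,M)$. From $X_0\sim\pi$, Mix can be simulated exactly until a failure event of negligible probability. The expected cost up to completion or failure is $\tilde O(md/\sqrt t)$.

*Proof.* Consider one flight. *Failure* is the first violation of a speed limit $|a_j\cdot v|\le L\hat s_j$.

Between bounces, $a_j\cdot v$ is affine in time. So any violation also occurs at an end of the flight, or just before or after a bounce. Under $\mu$ the velocity is Gaussian and independent of the position, and reflections preserve its law. By (A1), Lemma 4 and Cauchy–Schwarz in $v$, the expected number of bounces with a violation is $O(md\,t^{-1/2}e^{-cL^2})$. The ends of the flight contribute $O(me^{-cL^2})$. Failure thus has negligible probability.

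We store the current parabolic arc. Evaluating one slack or performing one bounce then costs $O(d)$. Pending events are kept in a priority queue.

Each constraint is *inspected* at time zero. When an inspection of $j$ finds slack $s$, the next one is scheduled after time $\max(s,\hat s_j/d)/(2L\hat s_j)$. Until then, $j$ is handled in one of two ways.

* **Far, if $s\ge\hat s_j/d$.** The slack stays in $[s/2,3s/2]$. Propose bounces at the constant rate $2u_jL\hat s_j/s\ge\lambda_j$, and accept each with probability $\lambda_j$ divided by this rate. The expected number of proposals is at most $u_j\lesssim1$.
* **Near, if $s<\hat s_j/d$.** The slack stays below $3\hat s_j/(2d)$. Draw the next bounce of $j$ on the current arc exactly. It occurs when the total decrease of $u_j\log s_j$ reaches a standard exponential variable, and finding this time requires solving a quadratic equation. Redraw it after every bounce.

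Both rules are exact until failure.

The integral of $L\hat s_j/(s_j+\hat s_j/d)$ between consecutive inspections of $j$ is at least $1/5$. By (1), this integrand has stationary mean $O(L\log 2d)$. So each constraint has $\tilde O(t^{-1/2})$ expected inspections and proposals.

By Lemma 5 there are $O(dt^{-1/2})$ expected bounces. By (A1) and the second part of Lemma 4, the expected number of bounces while a given $j$ is near is $O(t^{-1/2})$. Altogether there are $\tilde O(mt^{-1/2})$ expected events and redraws, each costing $\tilde O(d)$. ∎

## 4. The path and its weights

### 4.1 Lifting and the schedule

Translate and scale so that $x_0=0$ and $r=1$, and normalize the rows of $A$. Put $S=100nR/\varepsilon$, $d=2n$, and
$$\Omega=\{(x^+,x^-)\in(0,S)^{2n}:x^+-x^-\in\operatorname{int}K\},\qquad\tilde\theta=(\theta_*,-\theta_*).$$
The map $(x^+,x^-)\mapsto x^+-x^-$ sends Lebesgue measure on $\Omega$ to the measure on $K$ with density
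$$\prod_j(S-|x_j|)\in[1-\varepsilon/100,\,1]\cdot S^n.\tag{8}$$
It therefore suffices to sample $\pi_{0,\tilde\theta}$ on $\Omega$.

From now on $m$, $A$ and $a_i$ refer to $\Omega$, which has at most five times as many constraints as $K$. The origin is a vertex of $\Omega$ at which only the $d$ *coordinate constraints* $x_j>0$ are tight. Every other constraint has $s_i(0)\ge1$ and $|a_i|\le\sqrt2$.

Set
$$\beta=e^{-L},\qquad h=L^{-6}.$$
The current measure is $\pi_{tw,\theta}$. The parameters $(t,\theta)$ follow a fixed schedule.

1. With $t=1$ and $\theta=\gamma\mathbf 1$, decrease $\gamma$ from $e^L$ to $e^{-L}$.
2. In one step, move $\theta$ linearly to $e^{-L}\tilde\theta$.
3. With $\theta=\gamma\tilde\theta$, increase $\gamma$ from $e^{-L}$ to $1$.
4. Decrease $t$ from $1$ to $h^2/d$.

In stages 1, 3 and 4, a step changes $\log\gamma$ or $\log t$ linearly by at most $L^{-10}/\sqrt d$. In total there are $N=O(L^{11}\sqrt d)$ steps. We parametrize each step by $[0,1]$.

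As long as $\sum_iw_i\lesssim d$, the part $f$ of the score due to the schedule satisfies
$$\|f-\mathbb Ef\|_{\psi_1}\lesssim L^{-10}\sqrt t.\tag{9}$$
This follows from Lemma 3(b) in stages 1 and 3, and from Lemma 3(a) in stage 4. In stage 2 the score is uniformly negligible on $\Omega$.

### 4.2 The fixed-point system

The algorithm maintains $y=(\log w,\xi)$, with one pair $y_i\in\mathbb R^2$ per constraint. Define
$$H=\sum_ie^{\xi_i}a_ia_i^\top,\qquad P_{ij}=e^{(\xi_i+\xi_j)/2}a_i^\top H^{-1}a_j,\qquad\sigma_i=P_{ii}.$$
The matrix $P$ is an orthogonal projection of rank $d$, and the $\sigma_i$ are its leverage scores. With $\ell$ computed under $\pi_{tw,\theta}$, we want both of the following to be small:
$$F_i=\xi_i+2\ell_i-(1-1/L)\log w_i,\qquad G_i=\log(\sigma_i+\beta)-\log w_i.$$
We combine them into the residual
$$E_i=\Big(F_i-2G_i,\ \ G_i+\frac{F_i-2G_i}{24L}\Big)\in\mathbb R^2.$$
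This combination is chosen to make the Jacobian strongly monotone. Call a state *balanced* if $\max_i|E_i|\le L^{-2}$.

**Lemma 8.** At a balanced state, $\sum_iw_i\lesssim d$ and $\hat s_i:=(w_ie^{-\xi_i})^{1/2}\asymp\bar s_i$. Moreover, every $M\asymp H^{-1}$ is adapted to $\pi_{tw,\theta}$ at level $t$.

*Proof.* Both $F_i$ and $G_i$ are $O(L^{-2})$. So $w_i\asymp\sigma_i+\beta$, which gives $\sum_iw_i\lesssim d$ and $w_i^{1/L}\asymp1$. The bound on $F_i$ now gives $e^{\xi_i}\asymp w_i/\bar s_i^2$. This proves the claim about $\hat s_i$, and also (A2).

Next, $|a_i|_M^2\asymp\sigma_ie^{-\xi_i}\lesssim\bar s_i^2$, which is (A1).

For (A3), rows with $\sigma_i\ge\beta$ have $w_i/|a_i|_M^2\asymp e^{\xi_i}$, so together they contribute $O(H)$. Each other row contributes $O(\beta)M^{-1}$, and $m\beta\le1$. ∎

**Lemma 9.** At a balanced state, the Jacobian $J=\partial E/\partial y$ has the following properties for every $\Delta\in(\mathbb R^2)^m$.

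(i) $\langle\Delta,J\Delta\rangle_w\ge\frac1{50L}\|\Delta\|_w^2$ and $\|J\Delta\|_w\lesssim\|\Delta\|_w$.

(ii) $(J\Delta)_i=J_i\Delta_i+O(\|\Delta\|_w)$, where the $2\times2$ matrices $J_i$ satisfy $\|J_i\|\lesssim1$ and $v^\top J_iv\ge|v|^2/(48L)$.

*Proof.* Write $\Delta=(p,q)$. The derivatives of $\ell$ and of $\log(\sigma+\beta)$ in this direction are $Bp$ and $\Lambda q$, where
$$(Bp)_i=\operatorname{Cov}\Big(\log s_i,\sum_jtw_jp_j\log s_j\Big),\qquad(\Lambda q)_i=\frac{\sigma_iq_i-\sum_jP_{ij}^2q_j}{\sigma_i+\beta}.$$
Consequently
$$J\Delta=\Big(k,\ \Lambda q-p+\frac{k}{24L}\Big),\qquad k=(2B+1+1/L)p+(I-2\Lambda)q.\tag{10}$$

Suppose first that $B$ and $\Lambda$ are self-adjoint in a common inner product, with spectra in $[0,1]$. Put $Q=\langle p-q,\Lambda(p-q)\rangle\ge0$. Expanding gives
$$\langle p,k\rangle+\langle q,\Lambda q-p\rangle=2\langle p,Bp\rangle+(1+1/L)\|p\|^2-\langle p,\Lambda p\rangle+Q\ge\|p\|^2/L+Q.$$
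Since $\langle q,\Lambda q\rangle\le2Q+2\|p\|^2$, we also have
$$\langle q,k\rangle\ge\|q\|^2-4\|p\|\|q\|-2\langle q,\Lambda q\rangle\ge\tfrac12\|q\|^2-12\|p\|^2-4Q.$$
Adding $1/(24L)$ times the second inequality to the first gives
$$\langle\Delta,J\Delta\rangle\ge\|\Delta\|^2/(48L).\tag{11}$$

By Lemma 3(a), $B$ has the required properties in $\langle\cdot,\cdot\rangle_w$. The matrix $(P_{ij}^2)$ is positive semidefinite, with nonnegative entries and row sums $\sigma_i$. So $\Lambda$ has the required properties in $\langle\cdot,\cdot\rangle_{\sigma+\beta}$. Hence $\Lambda'=\operatorname{diag}(e^{G_i-\max_jG_j})\Lambda$ has them in $\langle\cdot,\cdot\rangle_w$, and $\Lambda-\Lambda'$ has operator norm $O(L^{-2})$ there. Applying (11) with $\Lambda'$ proves (i).

For (ii), Lemma 3(a) and (c) give $\|Bp\|_\infty\lesssim\|p\|_w$. Also $P_{ij}^2\le\sigma_i\sigma_j$, so
$$\Big|\sum_jP_{ij}^2q_j\Big|\le\sigma_i^{1/2}\Big(\sum_jP_{ij}^2q_j^2\Big)^{1/2}\le\sigma_i\|q\|_\sigma\lesssim\sigma_i\|q\|_w .$$
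We may therefore take $J_i$ to be (10) with the scalars $B=0$ and $\Lambda=\sigma_i/(\sigma_i+\beta)$. Inequality (11) applies to it. ∎

### 4.3 Tracking the solution

Define a mixed norm and a potential by
$$\|\Delta\|_{\rm mix}=\max\Big(\max_i|\Delta_i|,\ L^2\|\Delta\|_w\Big),\qquad\phi(a,b)=\cosh(L^4a)+\cosh(L^4b).$$

**One step.** Given estimates $\hat E_i$, put $g_i=\nabla\phi(\hat E_i)/w_i$. Let $\Delta$ maximize $\langle g,\Delta\rangle_w$ subject to $\|\Delta\|_{\rm mix}\le1$. Replace $y$ by $y-h\Delta$, and advance the schedule by one step.

Explicitly, $\Delta_i=g_i/\max(\nu,|g_i|)$, with $0/0=0$, where $\nu\ge0$ is the least value that makes $\Delta$ feasible. It can be found by sorting. In the analysis, $y$ moves linearly during the step.

**Proposition 10.** Suppose that initially $\max_i|E_i|\lesssim h$. Suppose also that $\max_i|\hat E_i-E_i|\lesssim h$ at the start of each step, as long as the path so far is balanced. Then the whole path is balanced, and a step at level $t$ has length $O(h\sqrt t)$.

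*Proof.* Let $\Gamma=\sum_i\phi(E_i)$, so that initially $\Gamma\lesssim m$. We show that $\dot\Gamma\le m$ while the path is balanced.

Fix a step, and freeze the weights in all norms at its start. The actual weights change by factors $e^{\pm h}$, so Lemma 9 holds throughout the step with $c/L$ in place of $1/(50L)$.

Write $g_i=(\nu+\nu_i)\Delta_i$, where $\nu_i=(|g_i|-\nu)_+$ vanishes unless $|\Delta_i|=1$. The dual norm of $g$ is
$$\|g\|_*=\langle g,\Delta\rangle_w=\nu\|\Delta\|_w^2+\sum_iw_i\nu_i.$$
Apply Lemma 9(i) to the part $\nu\Delta$ of $g$, and Lemma 9(ii) to the rest. Since $\|\Delta\|_w\le L^{-2}$,
$$\langle g,J\Delta\rangle_w\ge\frac cL\nu\|\Delta\|_w^2+\sum_iw_i\nu_i\Big(\frac1{48L}-\frac C{L^2}\Big)\gtrsim\frac{\|g\|_*}L .$$
Lemma 9 also gives $\|J\Delta\|_{\rm mix}\lesssim1$.

The schedule affects $E$ only through $\ell$. By (9) and Lemma 3(c),
$$\dot E=-hJ\Delta+\zeta,\qquad\|\zeta\|_{\rm mix}\lesssim L^{-8}.$$
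In particular $\|\dot E\|_{\rm mix}\lesssim h$, and $|E_i-\hat E_i|\lesssim h$ throughout the step. Therefore
$$|\nabla\phi(E_i)-w_ig_i|\lesssim L^4h\,(w_i|g_i|+L^4).$$
Using $\sum_iw_i|g_i||\dot E_i|\le\|g\|_*\|\dot E\|_{\rm mix}$ and $h=L^{-6}$, we conclude that
$$\dot\Gamma\le\big(-ch/L+CL^{-8}+CL^4h^2\big)\|g\|_*+CL^8h^2m\le m.$$

Thus $\Gamma\le m(N+C)\le e^L$, which forces $\max_i|E_i|\le2L^{-3}$. By continuity, the path never stops being balanced.

Finally, by Lemma 3(a), the change in $w$ contributes length $O(h\sqrt t\,\|\Delta\|_w)$. Adding (9) gives the length bound. ∎

### 4.4 The starting point

Start with $w_j=1$ on the coordinate constraints and $w_i=\beta$ on all others. The initial density is proportional to
$$\prod_{j\le d}x_je^{-e^Lx_j}\cdot\mathbf 1_\Omega\prod_{\text{other }i}\big(s_i(x)/s_i(0)\big)^\beta .$$
On the positive orthant, the second factor lies between $1-C|x|$ and $e^{C|x|}$. So the initial law is within negligible distance of a product of Gamma laws of shape $2$, which we sample directly. The integral of $e^{-U}$ is, up to negligible relative error,
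$$e^{-2dL}\prod_{\text{other }i}s_i(0)^\beta .\tag{12}$$

By (1) and Bernstein's inequality, averaging over $\lceil L^2/h^2\rceil$ independent samples gives an estimate $\hat\ell$ with $\|\hat\ell-\ell\|_\infty\lesssim h$, except with negligible probability. Set $\xi=(1-1/L)\log w-2\hat\ell$. Then $|F_i|\lesssim h$.

Moreover $H\gtrsim e^{2L}I$, so every non-coordinate row has $\sigma_i\lesssim\beta e^{-2L}$. Since $\sum_i\sigma_i=d$ and $\sigma_i\le1$, every coordinate row has $1-\sigma_j$ negligible. All $G_i$ are therefore negligible, and the initial hypothesis of Proposition 10 holds.

## 5. Implementation and proof of Theorem 1

### 5.1 An ideal algorithm

We first allow exact independent samples and exact linear solves.

Divide the steps into *blocks*. A block that starts at level $t$ has $\lceil t^{-1/2}\rceil$ steps, except that the last block may be shorter. Since $t\ge h^2/d$, the level changes by at most a constant factor within a block.

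**Estimating $\ell$.** At the start of each block, take $\lceil L^2/h^2\rceil$ samples. For each one, record the numbers $\log(s_i/\hat s_i)$, clipped to $[-L,L]$ and rounded to multiples of $e^{-L}$. One record has entropy $O(mL)$. Averaging gives $\ell$ within $O(h)$, except with negligible probability.

While the path is balanced, a block has length $O(h)$ by Proposition 10. By Lemma 3(d), the estimate stays accurate within $O(h)$ for the whole block.

**Estimating $\sigma$.** At every step, let $\hat\sigma_i$ be the average of $(P\eta)_i^2$ over $\lceil L^2/h^2\rceil$ fresh standard Gaussian vectors $\eta$. Then $\hat\sigma_i=(1\pm h)\sigma_i$ for all $i$, except with negligible probability. Record $\log(\hat\sigma_i+\beta)$ plus independent noise uniform on $[-h,h]$. The noise will hide the errors of approximate linear solves.

These records give estimates $\hat E$ as required by Proposition 10. So the ideal path is balanced except with negligible probability.

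**Finishing.** At the end, $u=tw$ satisfies $\sum_iu_i\lesssim h^2$. By Lemma 3(a), the path $\pi_{au,\tilde\theta}$, $0\le a\le1$, has length at most $C\int_0^1h\,a^{-1/2}\,da\lesssim h$. Lemma 3(d) extends to the endpoint $a=0$ by continuity.

Hence the event $\max_i|\log(s_i/\hat s_i)|>L$ is negligible under both $\pi_{u,\tilde\theta}$ and $\pi_{0,\tilde\theta}$. Outside this event, $\prod_i(\hat s_i/s_i)^{u_i}\in[1/2,2]$.

Draw a sample and accept it with probability $\min\{1,\frac12\prod_i(\hat s_i/s_i)^{u_i}\}$, making at most $\lceil L\rceil$ attempts. The output is within negligible distance of $\pi_{0,\tilde\theta}$.

### 5.2 Maintaining the matrix

**Lemma 11.** Along any fixed balanced sequence of steps, one can maintain $M\asymp H^{-1}$, the product $AM$, and an $O(md)$-time sampler for $N(0,M)$. The failure probability is negligible, and the expected total cost is $\tilde O(md^{3/2})$.

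*Proof.* Keep a lazy copy $\bar y=(\log\bar w,\bar\xi)$ of $y$. After step $k$, *refresh* row $i$ by setting $\bar y_i=y_i$ if, for some $j$ with $2^j\mid k$, the total movement of $y_i$ in the last $2^j$ steps is at least $1/L$. The time since the last refresh splits into $O(\log N)$ aligned dyadic intervals, each with movement below $1/L$. So $|\bar y_i-y_i|\lesssim1$ always.

Suppose row $i$ is refreshed because of $j$. Take the shortest final part of that window in which its movement is at least $1/L$. On this part, $w_i$ stays within a constant factor of its current value. By Cauchy–Schwarz,
$$w_i\lesssim L^22^j\sum_{\text{steps in the window}}w_i^{\rm step}\,|h\Delta_i^{\rm step}|^2 .$$
Each step has $\|h\Delta\|_w\le1$. Summing over $i$ and $j$, the rows refreshed at step $k$ have total weight $O(L^24^{j(k)})$, where $2^{j(k)}$ is the largest power of two dividing $k$.

Draw independent uniform variables $\upsilon_i\in[0,1]$ once, at the start. Put $p_i=\min(1,L^2\bar w_i)$ and
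$$M^{-1}=\sum_{i:\ \upsilon_i\le p_i}\frac{e^{\bar\xi_i}}{p_i}\,a_ia_i^\top .$$
The leverage scores for $\bar\xi$ are $O(\bar w_i)$. By the matrix Chernoff bound [24], $M^{-1}\asymp H$ at any given step, except with probability $2de^{-cL^2}$. To sample $N(0,M)$, apply $M$ to $\sum_i(e^{\bar\xi_i}/p_i)^{1/2}\eta_ia_i$, summed over the selected rows, with $\eta_i$ standard Gaussian.

At step $k$, the number $\rho$ of summands that change has expectation $O(L^44^{j(k)})$. If $\rho\le d$, update $M$ and $AM$ by the Woodbury identity. Splitting the products into $\rho\times\rho$ blocks and using $\omega<5/2$, this costs $O(md\sqrt\rho)$. If $\rho>d$, recompute both at cost $O(md^{3/2})\le O(md\sqrt\rho)$.

Initialization costs $O(md^{3/2})$. By Jensen's inequality, the updates have expected cost $\tilde O(md\sum_{k\le N}2^{j(k)})=\tilde O(mdN)$. ∎

The ideal sequence of states does not depend on the $\upsilon_i$, so Lemma 11 applies to it. Call a history *good* if all estimates so far are accurate, all states are balanced, and $M\asymp H^{-1}$ throughout. The ideal history is good except with negligible probability. On a good history, Lemma 8 allows us to use Propositions 6 and 7.

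### 5.3 The actual algorithm

The actual algorithm keeps one particle $X$, initialized as in Section 4.4. The *history* consists of the $\upsilon_i$ and all records. It does not include $X$. In the ideal algorithm, $X$ is redrawn independently after each use and at the end of each block. We replace the ideal operations by the following three.

**Read.** To use a sample, compute its record $Z$ from $X$ and then apply Mix. In the finishing stage, $Z$ is the acceptance bit, and on acceptance we output $X$ instead of mixing.

Suppose $X$ has the current law $\pi$ given a good history. By Propositions 6 and 7, the result is within negligible distance of the same record followed by an independent redraw. The expected cost is $\tilde O(md/\sqrt t)$.

**Move.** At the end of a block, apply Mix for the new measure $\pi'$. The steps of the block do not look at $X$, so its conditional law is still the old measure $\pi$.

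By Lemma 3(d), $\pi$ is within negligible distance of a law $\rho\le3\pi'$. Write $\pi'=\frac13\rho+\frac23\rho'$, and apply Proposition 6 with $Z$ the label of the component. This shows that Mix takes $\rho$ to within negligible distance of $\pi'$. Its expected cost and failure probability are at most three times their stationary values.

**Solve.** Computing $P\eta$ requires one linear solve in $H$. Use $O(L)$ Richardson iterations preconditioned by $M$, each costing $O(md)$. This gives $P\eta$ within $e^{-3L}|\eta|$.

Except with negligible probability, each $\log(\hat\sigma_i+\beta)$ then has error at most $e^{-L}$. After the uniform noise is added, the record is within negligible total variation distance of the ideal record.

**Accuracy.** Each actual operation, applied to the ideal joint law of history and particle, produces a law within negligible distance of the next ideal joint law. There are $\tilde O(N)$ operations. By the triangle inequality, the actual and ideal laws stay within negligible distance at every stage, including the output.

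**Cost.** A block at level $t$ uses $\tilde O(1)$ calls to Mix, costing $\tilde O(md/\sqrt t)$. For a full block this is $\tilde O(md)$ per step. The last block and the finishing stage cost $\tilde O(md^{3/2})$, since $t\ge h^2/d$. Add the solves and Lemma 11. The expected costs, computed from ideal inputs on good histories and up to failure, then sum to at most some $T_0=\tilde O(md^{3/2})$.

Stop the algorithm and return $x_0$ if it meets an undefined operation or uses $100T_0/\varepsilon$ operations. With this cap, all negligible events together add at most $1$ to the expected cost. The expected cost is thus at most $2T_0$, and by Markov's inequality the cap is reached with probability at most $\varepsilon/50$.

Finally, map the output to $x^+-x^-$. By (8), the total error is less than $\varepsilon$. This proves Theorem 1. ∎

## 6. Proof of Theorem 2

Run the algorithm with $\theta_*=0$. Let $\pi^{(0)},\pi^{(1)},\dots$ be the measures at the block boundaries, followed by the uniform measure on $\Omega$. There are at most $N+1$ consecutive pairs, each joined by a path of length $O(h)$.

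Let $f_j=e^{-U}$ be the unnormalized density of $\pi^{(j)}$, and $\mathcal Z_j$ its integral. The first integral is given by (12). The last is $\operatorname{vol}\Omega$, which determines $\operatorname{vol}K$ within a factor $1\pm\varepsilon/50$ by (8).

Once $f_{j+1}$ is known, and before the Move, estimate
$$\mathcal Z_{j+1}/\mathcal Z_j=\mathbb E_{\pi^{(j)}}[f_{j+1}/f_j]$$
by an average over $k=\lceil CN/\varepsilon^2\rceil$ additional Reads. These use a saved copy of the matrices from the start of the block. Each Read records $\log(f_{j+1}/f_j)$, clipped to $[-e^{3L},e^{3L}]$ and rounded to a multiple of $e^{-L}$. The record has entropy $O(L)$. Clipping has negligible probability by (1), because $|\theta\cdot x|\le e^{2L}$ on $\Omega$ and $|\ell_i|\lesssim e^L$ along the path. (For the last bound, first discard the constraints of $K$ at distance more than $R$ from $x_0$, which are redundant.)

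As in Section 5.3, it suffices to analyze the ideal algorithm. There, conditionally on the path, the additional samples are independent.

Let $Y_j=\pi^{(j+1)}/\pi^{(j)}$. By Lemma 3(d), the event $\{Y_j>4\}$ has probability at most $2e^{-L}$ under both measures. So we may replace $Y_j$ by $Y_j\mathbf 1\{Y_j\le4\}$. Under $\pi^{(j)}$, this variable has mean $1-O(e^{-L})$ and second moment at most $4$.

The product of the sample averages then has negligible relative bias, and relative variance at most
$$(1+5/k)^{N+1}-1\le\varepsilon^2/100 .$$
By Chebyshev's inequality, its relative deviation from its mean is at most $\varepsilon/2$ with probability at least $0.96$.

The additional Reads cost $\tilde O(k\,md^{3/2})=\tilde O(mn^2/\varepsilon^2)$. Imposing a time cap as before completes the proof. ∎
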